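# Every exhaustion of a planar domain has a uniformizing refinement

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rajala proved that every exhaustion of a countably connected domain has a refinement whose Koebe maps converge to a conformal map onto a circle domain. We prove this for every domain in the Riemann sphere. The main new tool is a stability theorem for Koebe maps under random changes of the small complementary components.

## 1. Introduction

A *circle domain* is a domain in $\hat{\mathbb C}$ whose complementary components are closed disks or points. An *exhaustion* of a domain $\Omega$ is an increasing sequence of domains $\Omega_j$ with union $\Omega$, each bounded by finitely many disjoint Jordan curves in $\Omega$. By Koebe's theorem, $\Omega_j$ has a conformal map onto a circle domain, unique if it fixes three given points. We call it the *Koebe map*. Following Rajala [R], an exhaustion $(D_j)$ is a *refinement* of $(\Omega_j)$ if each complementary component of $D_j$ is a complementary component of some $\Omega_k$ with $k\ge j$.

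**Previous results.**

- He and Schramm [HS] proved that every countably connected domain is conformally equivalent to a circle domain. Schramm [S] gave another proof using transboundary extremal length.
- Rajala [R, Theorem 1.3] proved that every exhaustion of a *countably connected* domain has a refinement whose Koebe maps converge to a map onto a circle domain. Passing to a subsequence is not enough [R, Theorem 1.1].
- Ntalampekos and Rajala [NR] proved that a domain conformally equivalent to a circle domain has *some* exhaustion with such a limit.
- A 2026 preprint of OpenAI [O] proves Koebe's conjecture that every domain is conformally equivalent to a circle domain. As noted there, it follows with [NR] that every domain has some good exhaustion.

The last two results do not treat a prescribed exhaustion. The exhaustion in [NR] is built from an existing circle domain, and the finite models in [O] change the conformal structure outside a compact set. Our result removes the countability hypothesis from Rajala's theorem.

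**Main Theorem.** *Every exhaustion of every domain $\Omega\subset\hat{\mathbb C}$ has a refinement whose Koebe maps converge locally uniformly to a conformal map of $\Omega$ onto a circle domain.*

This implies all the existence statements above, including Koebe's conjecture. The proof uses none of them.

**Outline.** Sections 2–4 concern finitely connected domains. We show that if holes are chosen independently at random, and each unchosen region is small with high probability, then in some outcome all unchosen regions are small. Section 5 introduces a compact space of limits of refinements. In Section 6, a fixed point argument shows that in any such limit, rounding finitely many components makes all the others small. Section 7 finishes with a Baire category argument in a minimal invariant set.

Besides classical facts, we use two published theorems.

**Theorem A** (Bonk [B, Corollary 9.13], in logarithmic coordinates). *Let $P_0,P_1,h_1,\dots,h_n$ be disjoint closed Jordan regions in $\hat{\mathbb C}$. There is a homeomorphism of the closed annulus between $P_0$ and $P_1$ onto a cylinder $(\mathbb R/\mathbb Z)\times[0,H]$ that is conformal off the $h_i$ and maps each $h_i$ onto an axis-parallel square of side less than $1$.*

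Let $\omega\in\{0,1\}^n$ have independent bits, each equal to $1$ with probability $\pi\in(0,1/2]$. Put $\operatorname{Stab}_\rho(E)=\mathbb P(\omega,\tilde\omega\in E)$, where $\tilde\omega$ has the same law as $\omega$ and the pairs $(\omega_j,\tilde\omega_j)$ are independent, each with correlation $\rho$.

**Theorem B** (Keevash–Lifshitz–Long–Minzer [KLLM, Theorem 1.8]). *For every $\kappa>0$ there are $r\in\mathbb N$ and $\eta_0>0$, independent of $n$ and $\pi$, with the following property. If $\mathbb P(E\mid \omega_j=1\text{ for all }j\in J)\le\eta_0$ whenever $|J|\le r$, then $\operatorname{Stab}_\rho(E)\le\kappa\,\mathbb P(E)$ for $0\le\rho\le1/2$.*

Theorem B is stated there for sequences. The uniform form also follows directly from [KLLM, Theorem 1.3], which in their notation says $\|T_{1/5}h\|_4^4\le\|h\|_2^2\max_S I_S(h)$. Indeed, the hypothesis gives $I_S(1_E)\le8^r\eta_0$ for $|S|\le r$. So the part $g$ of $1_E$ of degree at most $r$ has $\|g\|_4^4\le5000^r\eta_0\mathbb P(E)$. Hölder's inequality then gives $\operatorname{Stab}_\rho(E)\le(2^{-r}+(5000^r\eta_0)^{1/4})\mathbb P(E)$.

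Throughout, $C$ denotes absolute constants, $\mathbb D(z,r)$ is a closed disk, and $N_\gamma(E)$ is the closed $\gamma$-neighborhood of $E$.

## 2. Cutsets and distortion

Fix $\Omega\ne\hat{\mathbb C}$ and an exhaustion $(\Omega_j)$. After a Möbius map and passage to a subsequence, we may assume that $\{|z|\ge1\}\cup\{\infty\}\subset\Omega_1$ and $\overline{\Omega_j}\subset\Omega_{j+1}$.

An *end* is a component of $\hat{\mathbb C}\setminus\Omega$. A *node of level $j$* is a component of $\hat{\mathbb C}\setminus\Omega_j$ that contains an end. Nodes are closed Jordan regions, and any two are nested or disjoint. Let $V_j(x)$ be the node of level $j$ containing the end $x$. We also regard a node as the set of ends it contains. These sets form a clopen basis of a compact topology on the set $K$ of ends.

A *cutset* $A$ is a finite family of disjoint nodes covering $K$. Its members are its *holes*. Put $D_A=\hat{\mathbb C}\setminus\bigcup A$. Let $f_A$ be the conformal map of $D_A$ onto a circle domain with $f_A(z)=z+O(1/z)$ at $\infty$. Extend it to a homeomorphism of $\hat{\mathbb C}$, so that holes map onto disks. Write
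$$|E|_A=\operatorname{diam}f_A(E).$$
We use this notation for a node only when no hole of $A$ properly contains it.

By the classical bound for normalized univalent maps, $f_A$ maps every node into $\mathbb D(0,2)$, and $f_{A'}\circ f_A^{-1}$ maps $\mathbb D(0,R)$ into $\mathbb D(0,2R)$ for $R\ge2$. In particular,
$$\sum_{h\in A}|h|_A^2\le16. \tag{1}$$

We use Schramm's transboundary metrics [S]. Given finitely many disjoint holes in a Riemann surface, a *metric* consists of a Borel conformal density $\lambda\ge0$ off the holes and a weight $w(h)\ge0$ for each hole. Its *mass* is $\int\lambda^2+\sum w(h)^2$. The *length* of a curve is the integral $\int\lambda\,d\mathcal H^1$ over its trace off the holes, plus the weights of the holes it meets.

Suppose $g$ is a homeomorphism into $\mathbb C$ that is a $2$-quasiconformal diffeomorphism off the holes. Its *pull-back metric* is $\lambda=\|Dg\|$, $w(h)=\operatorname{diam}g(h)$. Then $\int\lambda^2$ is at most twice the area of the image, and every arc $\alpha$ has length at least $\operatorname{diam}g(\alpha)$.

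The next lemma is a standard length–area estimate. The device of omitting a bounded number of disks appears in [B].

**Lemma 1.** *Let the holes be round disks in $\mathbb C$, and take a metric of mass $M$. Let $\mathbb A_k=\{\rho_k\le|\zeta-z|\le2\rho_k\}$ for $1\le k\le n$, where $\rho_{k+1}\le\rho_k/2$. Call a disk* huge at scale $k$ *if it meets $\mathbb A_k$ and has diameter at least $100\rho_k$.*

*(a) At most two disks are huge at each scale. Each disk meets at most seven annuli at whose scales it is not huge.*

*(b) For some $k$, a circle about $z$ in the interior of $\mathbb A_k$ has length at most $C\sqrt{M/n}$ when the disks huge at scale $k$ are omitted. If no disk meets two annuli, nothing need be omitted.*

*Proof.* (a) Three huge disks would contain disjoint disks of radius $50\rho_k$ centered in $\mathbb D(z,52\rho_k)$. This is impossible because $52\sqrt3<100$. If a disk of diameter $d$ at distance $a$ from $z$ meets $\mathbb A_k$ and is not huge, then $(a+d)/102<\rho_k\le a+d$.

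(b) Let $M_k$ be the mass carried by $\mathbb A_k$ and the non-omitted disks meeting it. Then $\sum M_k\le7M$. By area, the disks $\Delta$ meeting $\mathbb A_k$ satisfy $\sum\min(\operatorname{diam}\Delta,\rho_k)^2\le C\rho_k^2$. By Cauchy–Schwarz, the mean length of the circles in $\mathbb A_k$ is at most $C\sqrt{M_k}$. ∎

**Lemma 2.** *Let $0<\ell\le1$. Let $\Delta_1,\Delta_2\subset\mathbb D(0,2)$ be disjoint disks, and let $C_i\subset N_\ell(\Delta_i)$ be compact convex sets, possibly empty. Let $J\subset\mathbb C$ be a Jordan curve such that each component of $J\setminus(C_1\cup C_2)$ has diameter at most $\ell$. Then every connected set $Q$ inside $J$ that misses $C_1\cup C_2$ has diameter at most $C\sqrt\ell$.*

*Proof.* The convex set $T=N_\ell(C_1)\cap N_\ell(C_2)$ lies in a lens of diameter at most $C\sqrt\ell$. Suppose that $\operatorname{diam}Q>\ell$ and that there is $z\in Q\setminus T$. Then $J$ meets $C_1\cup C_2$.

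Consider an arc of $J\setminus(C_1\cup C_2)$ with both endpoints in the same $C_i$. With its chord it forms a loop of diameter at most $\ell$ missing $Q$, so this loop does not wind around $z$. Replacing all such arcs by their chords therefore preserves the winding number about $z$. (All but finitely many can be replaced by one straight-line homotopy avoiding $z$.)

The other arcs lie in $T$. So $C_1\cup T\cup C_2$ separates $z$ from $\infty$. This contradicts Janiszewski's theorem, since $C_1\cap T$ and $(C_1\cup T)\cap C_2=T\cap C_2$ are convex. ∎

**Lemma 3.** *Let $z\in\mathbb D(0,2)$ and $0<4r\le R\le1$. Suppose the cutsets $A,A'$ have the same holes meeting $f_A^{-1}(\{r\le|\zeta-z|\le R\})$. Let $Q$ be a connected set that contains every hole of $A$ it meets, with $f_A(Q)\subset\mathbb D(z,r)$. Then $|Q|_{A'}\le C(\log(R/r))^{-1/4}$.*

*Proof.* We may assume $R/r$ is large. On the annulus, the pull-back metric of $g=f_{A'}\circ f_A^{-1}$ has mass at most $C$. Lemma 1 gives a circle surrounding $f_A(Q)$ of length at most $C(\log(R/r))^{-1/2}$, with at most two huge disks omitted. These disks are too large to lie in $f_A(Q)$, so they miss it. Apply Lemma 2 to the images under $g$. ∎

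**Corollary 4.** *For all $\varepsilon>0$ and $k$ there is $\delta>0$ with the following property. If $A,A'$ have the same holes outside the nodes $v_1,\dots,v_k$, and $|v_i|_A\le\delta$ for all $i$, then $|v_i|_{A'}\le\varepsilon$ for all $i$.*

*Proof.* Take $z\in f_A(v_i)$. The distances from $z$ to points of $\bigcup_j f_A(v_j)$ fill $k$ intervals of length at most $\delta$. They miss an interval $[r,R]\subset[\delta,1]$ with $R/r\to\infty$ as $\delta\to0$. Apply Lemma 3. ∎

## 3. Replacing holes at random

In the setting of Theorem A, call $P_0,P_1$ the *plates*, the annulus between them the *ring*, and $H$ its *height*. The *flat metric* on the cylinder has density $1$, and each square has its side as weight. It has mass $H$, and every path joining the plates has flat length at least $H$.

Conversely, suppose all such paths have length at least $L$ in a metric of mass $M$. Integration over vertical segments and Cauchy–Schwarz give
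$$H\ge L^2/M. \tag{2}$$
In particular the height is well defined.

Assign to each hole $h$ a finite family of disjoint closed Jordan regions contained in $h$. To *replace* $h$ means to use these regions as holes in its place. Let $H_h$ be the height after replacing $h$ alone. The next estimate is the key to the proof.

**Lemma 5.** $\displaystyle\sum_h(H-H_h)_+\le C(H+1)$.

*Proof.* Work in the cylinder, with distances in the maximum norm. A *block* is a square or one of the two boundary circles. Let $[b(P),t(P)]$ be the range of heights of a block $P$. Let $s(P)$ be its side, with $s(P)=1$ for a boundary circle. Put $s(P,P')=\min(s(P),s(P'))$.

Let $Q$ be the square of $h$, let $\ell$ be its side, and let $N=N_\ell(Q)$. A block is *big for $Q$* if it meets $N$ and either is a boundary circle or has side at least $100\ell$. At most $C$ blocks are big. Say that $Q$ *bridges* $(P,P')$ if both are big for $Q$ and $t(P)<b(P')$. We claim that
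$$(H-H_h)_+\le m:=C\ell^2+C\ell\sum_{Q\text{ bridges }(P,P')}s(P,P'). \tag{3}$$

If $Q$ bridges the two boundary circles, then $H\le3\ell$ and (3) holds. Otherwise modify the flat metric as follows.

- Set it equal to zero on $Q$ and on the new holes in $Q$.
- Double the density on $N\setminus Q$, and double the weights of the other non-big squares meeting $N$.
- For each bridged pair, add $\ell$ to the weight of a member of smallest side. This member is a square.

The new mass is at most $H+m$. We check that every path $\gamma$ from the bottom circle to the top circle has new length at least $H$. This is clear if $\gamma$ misses $Q$. Otherwise its flat length outside $Q$ is at least $H-\ell$. Let $\gamma_1$ be its part up to the first visit to $Q$, and $\gamma_2$ its part from the last visit on.

If some $\gamma_i$ meets no big block, it joins $Q$ to the complement of $N$. The $1$-Lipschitz function $\operatorname{dist}(\cdot,Q)$ takes every value in $(0,\ell)$ on it, so the doubling adds at least $\ell$.

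Otherwise $\gamma_1$ meets a big block $P$ and $\gamma_2$ meets a big block $P'$. The heights of $\gamma_1\cup P$ cover $[0,t(P)]$, and those of $\gamma_2\cup P'$ cover $[b(P'),H]$. If $t(P)\ge b(P')$, the flat length outside $Q$ is already at least $H$. If not, $Q$ bridges $(P,P')$ and $\gamma$ collects the extra weight $\ell$.

Now (2) gives $H_h\ge H^2/(H+m)\ge H-m$, proving (3).

It remains to sum (3) over $Q$. We have $\sum\ell^2\le H$. Fix a bridged pair and put $s=s(P,P')$ and $g=b(P')-t(P)$. A square bridging this pair has $g/3\le\ell\le s$.

Consider the bridging squares with $a/2<\ell\le a$. All their points are within distance $2a$ of both $P$ and $P'$, so they lie in a horizontal strip of height at most $4a$. Suppose such a point has horizontal distance greater than $2a$ from the vertical sides of $P$ and $P'$. Then its horizontal coordinate lies in the projections of both blocks. It belongs to neither block and both are big, so its height lies between $t(P)$ and $b(P')$.

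Hence these squares have total area at most $Ca^2+gs$, and their sides sum to at most $C(a+gs/a)$. Summing over dyadic $a\in[g/3,2s]$, the sides of all squares bridging $(P,P')$ sum to at most $Cs$.

The sum of (3) is therefore at most $CH+C\sum s(P,P')^2$, summed over bridged pairs. If a square $P$ is a smaller member of such a pair, the other member is within distance $s(P)$ of it. By area this occurs for at most $C$ pairs. The pair of boundary circles contributes $1$. So $\sum s(P,P')^2\le C(H+1)$. ∎

**Corollary 6.** *Given $H_0\in(0,1]$ and $\beta>0$, there is $\theta>0$ with the following property. If $H\ge H_0$ and holes are replaced independently with probabilities $\theta_h\le\theta$, then the new height is at least $H_0/2$ with probability at least $1-\beta$.*

*Proof.* For any configuration put $\psi=\min(H,H_0)$ and $\psi_h=\min(H_h,H_0)$. Lemma 5, applied to that configuration, gives $\sum(\psi-\psi_h)_+\le C$, summed over the holes not yet replaced. This is immediate if $H\le2$. If $H>2$, use $(\psi-\psi_h)_+\le(H-H_h)_+/(H-1)$.

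Take $\theta\le1/2$ and use the probabilities $u\theta_h$ with $0\le u\le1$. As in the Margulis–Russo formula,
$$\frac d{du}\mathbb E\psi=-\sum_h\frac{\theta_h}{1-u\theta_h}\,\mathbb E\big[1_{\{h\text{ not replaced}\}}(\psi-\psi_h)\big]\ge-C\theta .$$
So $\mathbb E(H_0-\psi)\le C\theta$ at $u=1$. Apply Markov's inequality. ∎

## 4. The finite problem

Fix a cutset $A$ and finitely many disjoint nodes $v_i$, $i\in I$, none properly contained in a hole. For $F\subset I$, obtain $A_F$ from $A$ by making each $v_i$ with $i\in F$ a single hole. Put $f_F=f_{A_F}$. For every $i\in I$, call $d_F(i)=|v_i|_{A_F}$ the *size* of $i$. The constants in this section do not depend on $\Omega$, $A$ or the nodes.

**Proposition 7.** *For every $\varepsilon\in(0,1)$ there is $\delta=\Theta(\varepsilon)\in(0,\varepsilon)$ with the following property. Let $G\subset I$. Obtain $F$ from $G$ by deleting elements independently with probabilities at most $1/2$, where only elements with $d_G(i)\le\delta$ may be deleted. Then, with probability at least $1-\varepsilon$, all $i\in I$ satisfy*
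$$\min(d_F(i),d_G(i))\le\delta\quad\Longrightarrow\quad\max(d_F(i),d_G(i))\le\varepsilon .$$

*Proof.* In Steps 1–3 we assume that the deletion probabilities are at most a small absolute constant $\theta$. We choose $n$ large in terms of $\varepsilon$, and then $\delta\le4^{-2n}/100$ small in terms of $n$.

*Step 1: good rings.* Identify the sphere with its image under $f_G$, so that the holes of $A_G$ are disks. Let $Z$ be a $4^{-2n}$-net in $\mathbb D(0,8)$ with $|Z|\le C2^{8n}$. Put $\rho_k=4^{-k}$ for $n\le k<2n$.

For $z\in Z$ and each such $k$ we build a ring. Call a hole *small* if its diameter is at most $\rho_k/100$. Take circles about $z$ with radii close to $1.1\rho_k$ and $1.9\rho_k$, tangent to no hole. The inner plate is the closed interior of the first circle together with the small holes meeting it. The outer plate is formed in the same way from the closed exterior of the second circle.

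The holes of the ring are the small holes between the plates. At most $C$ non-small holes meet the ring; call them *large*. They are never deleted, and we treat them as ordinary parts of the ring.

Give the sphere the conformal structure of the $f_G$-plane off the ring's holes, and the original structure on a small neighborhood of each of these holes. The two structures agree on their overlap, which lies in $D_{A_G}$. By uniformization the result is a Riemann sphere, so Section 3 applies. On the part of the ring in $D_{A_F}$, the map $f_F$ is conformal for this structure.

The Euclidean metric, with diameters as weights, shows by (2) that the height is at least an absolute constant $H_0\in(0,1]$. Deleting $i$ replaces $v_i$ by the holes of $A$ inside it. Call the ring *good* if its height after the deletions is at least $H_0/2$. Choose $\theta$ by Corollary 6 with $\beta=2^{-20}$.

For fixed $z$ the $n$ rings are disjoint, so they are good independently. The probability that at least $n/2$ of them are not good is at most $2^n\beta^{n/2}=2^{-9n}$. Thus, with probability at least $1-C2^{-n}$, every $z\in Z$ has at least $n/2$ good rings. Assume this event.

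*Step 2: suppose $d_G(i)\le\delta$.* Choose $z\in Z$ such that $v_i$ lies in all its inner plates. On each of its good rings take the pull-back metric of $f_F$, with density zero on the large holes. Let $M_k$ be its mass plus the sum of $|h|_{A_F}^2$ over the large holes that are not huge at scale $k$.

By (1) and Lemma 1(a), $\sum M_k\le C$. So some good ring has $M_k\le C/n$. The horizontal circles of its cylinder have mean length at most $(2M_k/H_0)^{1/2}$. The images of its non-huge large holes have total diameter at most $C\sqrt{M_k}$.

We obtain a Jordan curve around $v_i$ on which every arc avoiding the huge holes has $f_F$-image of diameter at most $C/\sqrt n$. There are at most two huge holes. They are holes of $A_F$ and miss $v_i$. Lemma 2 gives $d_F(i)\le Cn^{-1/4}\le\varepsilon$.

*Step 3: suppose $d_F(i)\le\delta$.* We may assume that $i$ was not deleted. For each $z\in Z$ select a good ring. Divide its flat metric by its height, restrict the density to $D_{A_F}$, and give each large hole weight $1$. This is a metric for $A_F$ of mass at most $C$ in which every arc joining the plates has length at least $1$. The maximum of these metrics over $z$ has mass at most $C2^{8n}$.

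Apply Lemma 1 to this maximum in the $f_F$-plane, about a point of $f_F(v_i)$, with radii between $\delta$ and $1$. If $\delta$ is small, we get a Jordan curve $J$ around $v_i$ of length less than $1$, after omitting at most two holes $h_1,h_2$ of $A_F$. These holes miss $v_i$.

In the $f_G$-plane, $J\subset\mathbb D(0,8)$. No arc of $J\setminus(h_1\cup h_2)$ joins the plates of a selected ring, so every such arc has diameter at most $4^{1-n}$. Each $h_j$ lies in a hole of $A_G$ missing $v_i$, namely $h_j$ itself or a deleted node. Lemma 2 gives $d_G(i)\le C2^{-n}\le\varepsilon$.

*Step 4: probabilities up to $1/2$.* Let $\Theta_0(\varepsilon)\le\varepsilon/2$ be the function obtained so far. Perform the deletions in $L$ rounds with probabilities at most $\theta$, where $L$ is absolute. Put $\varepsilon_0=\varepsilon/2$, $\varepsilon_{j+1}=\Theta_0(\varepsilon_j)$ and $\delta=\varepsilon_{2L}$.

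Apply Steps 1–3 to round $j$ with parameter $\varepsilon_{2L-j}$. Inductively, every element of initial size at most $\delta$ has size at most $\varepsilon_{2L-j}\le\varepsilon_L$ after round $j$. So we may also apply them to round $j$ with parameter $\varepsilon_{j-1}$. Going backwards through the rounds, final size at most $\varepsilon_L$ implies initial size at most $\varepsilon_0$. The total failure probability is at most $\sum\varepsilon_j\le\varepsilon$. ∎

**Proposition 8.** *For every $\varepsilon>0$ there are $\delta,\eta\in(0,1)$ with the following property. Let $F\subset I$ contain each $i$ independently with probability $t_i$. Suppose that*
$$\mathbb P(d_F(i)>\delta)<\eta\quad\text{whenever }t_i<1 .$$
*Then, with positive probability, $d_F(i)\le\varepsilon$ for all $i\notin F$.*

*Proof.* Assume $\varepsilon<1/10$. Put
$$\delta_1=\Theta(\varepsilon),\quad\delta_2=\Theta(\delta_1),\quad\delta_3=\Theta(\delta_2),\quad c=2^{-1-16/\delta_3^2},\quad\kappa=c^2\delta_3^2/320 .$$
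Take $r$ and $\eta_0<1/10$ from Theorem B, and put $\eta=\eta_0/(r+1)$. Take $\delta\le\delta_2$ from Corollary 4, for at most $r+1$ nodes and the bound $\delta_3$.

The hypothesis is an open condition. So we may perturb those $t_i$ that lie in $(0,1)$ to the form $1-(1-\pi)^{n_i}$ with $\pi\le1/2$ and $n_i\ge1$. This does not change the possible values of $F$. Give each such $i$ its own block of $n_i$ bits, and let $i\in F(\omega)$ when one of them equals $1$.

Let $\omega'$ be an independent copy of $\omega$. Put $F'=F(\omega')$, $\xi=\omega\vee\omega'$ and $G=F\cup F'$. Given $\xi$, each of $F$ and $F'$ arises from $G$ by independent deletions with probabilities at most $1/2$. Only elements with $t_i<1$ can be deleted.

*Step 1: the deletable elements of $G$ are usually all small.* Fix $i$ with $t_i<1$ and let
$$E_i=\{\omega:\ d_{F(\omega)\cup\{i\}}(i)>\delta_3\}.$$
Setting at most $r$ bits equal to $1$ adds to $F$ a fixed set $T$ of at most $r$ elements, all with $t_j<1$. By Corollary 4, $d_{F\cup T\cup\{i\}}(i)>\delta_3$ forces $d_F(j)>\delta$ for some $j\in T\cup\{i\}$. Hence $E_i$ satisfies the hypothesis of Theorem B.

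Two conditionally independent copies of $\omega$ given $\xi$ have bitwise correlation $(1-\pi)/(2-\pi)\le1/2$. Therefore
$$\mathbb E\big[\mathbb P(E_i\mid\xi)^2\big]\le\kappa\,\mathbb P(E_i).$$

Fix $\xi$ with $d_{G\cup\{i\}}(i)>\delta_2$. By (1), at most $16/\delta_3^2$ elements $j$ of $G\cup\{i\}$ have $d_{G\cup\{i\}}(j)>\delta_3$. They all lie in $F\cup\{i\}$ with probability at least $2c$. Conditionally on this, Proposition 7 with parameter $\delta_2$ shows that $E_i$ has probability at least $1/2$. So $\mathbb P(E_i\mid\xi)\ge c$, and consequently
$$\mathbb P(d_{G\cup\{i\}}(i)>\delta_2)\le c^{-2}\kappa\,\mathbb P(E_i).$$
Neither event depends on the bits of block $i$, and $\mathbb P(i\in G)\le2t_i$. Using (1) again,
$$\sum_{t_i<1}\mathbb P(i\in G,\ d_G(i)>\delta_2)\le\frac{2\kappa}{c^2}\sum_i\mathbb P(i\in F,\ d_F(i)>\delta_3)\le\frac1{10}.$$

*Step 2.* Suppose that every possible $F$ has an element $q(F)\notin F$ with $d_F(q(F))>\varepsilon$. By Step 1, with probability at least $9/10$ all deletable elements of $G$ have $d_G\le\delta_2$. On this event apply Proposition 7 to $(G,F)$ with parameter $\varepsilon$, and to $(G,F')$ with parameter $\delta_1$. With total probability at least $7/10$ we get first $d_G(q(F))>\delta_1$ and then $d_{F'}(q(F))>\delta_2$.

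But $t_{q(F)}<1$, and $F'$ is independent of $F$. So the last event has probability less than $\eta$, a contradiction. ∎

## 5. Limits of cutsets

Let $\mathcal C$ be the countable set of cutsets, and $\beta\mathcal C$ the compact Hausdorff space of ultrafilters on it. We say that *$\sigma$-most* cutsets have a property if the set of those having it belongs to $\sigma$. This is a clopen condition on $\sigma$.

A *state* is an ultrafilter $\sigma$ such that, for every $j$, $\sigma$-most cutsets have only holes of level greater than $j$. The states form a nonempty compact set $\mathcal X$.

By normality, $f_\sigma=\lim_{A\to\sigma}f_A$ is a conformal map on $\Omega$. For a node $V$, let $f_\sigma(V)$ denote the closed Jordan region in $\mathbb C$ bounded by $f_\sigma(\partial V)$. It is the Hausdorff limit of $f_A(V)$. The complementary components of $f_\sigma(\Omega)$ are the pairwise disjoint sets $f_\sigma(x)=\bigcap_jf_\sigma(V_j(x))$, $x\in K$. Put $|x|_\sigma=\operatorname{diam}f_\sigma(x)$.

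For clopen $U\subset K$, let $A|U$ be the set of holes of $A$ all of whose ends lie in $U$. States $\sigma,\tau$ *agree on $U$* if they have the same image under $A\mapsto A|U$. This is a closed relation. It implies that for each $Y\in\sigma$, $\tau$-most $A'$ satisfy $A'|U=A|U$ for some $A\in Y$. States *agree off* a finite set $F$ if they agree on every clopen set missing $F$.

A node $V$ is *$\gamma$-round in $A$* if $f_A(V)\subset N_\gamma(f_A(h))$ for some hole $h\subset V$. Every other hole $h'\subset V$ then has $|h'|_A\le\gamma$. The node is *$\gamma$-round in $\sigma$* if it is $\gamma$-round in $\sigma$-most $A$.

An end $p$ is *round in $\sigma$* if, for each $\gamma>0$, the node $V_k(p)$ is $\gamma$-round in $\sigma$ for all large $k$. This holds in particular when $|p|_\sigma=0$.

**Lemma 9.** *If for every $\gamma>0$ some node containing $p$ is $\gamma$-round in $\sigma$, then $f_\sigma(p)$ is a disk or a point.*

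*Proof.* The $\sigma$-limit of the disks $f_A(h)$ is a possibly degenerate disk $\Delta_\gamma$ that misses $f_\sigma(\Omega)$ and satisfies $f_\sigma(p)\subset N_\gamma(\Delta_\gamma)$. A subsequential limit as $\gamma\to0$ is a disk that misses $f_\sigma(\Omega)$ and contains the component $f_\sigma(p)$. It must equal that component. ∎

**Lemma 10 (locality).** *For every clopen $U$ and $\varepsilon>0$ there is $\varepsilon'>0$ such that the following holds whenever $\sigma,\tau$ agree on $U$ and $p\in U$.*

*(a) If $|p|_\sigma<\varepsilon'$, then $|p|_\tau<\varepsilon$.*

*(b) If $p$ is round in $\sigma$, then it is round in $\tau$.*

*Proof.* Write $U$ as a union of nodes of some level $j$, and put $V_k=V_k(p)$. By normality there is $R\in(0,1]$ such that $\operatorname{dist}(f_A(V_{j+1}),f_A(\partial V_j))>R$ for all $p$ and all $A$ whose holes have level greater than $j+1$. Lemma 3 applies with this $R$ to any two such cutsets with $A|U=A'|U$, and to any $z\in f_A(V_{j+1})$. Taking $Q=V_k$ with $k$ large proves (a).

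For (b), part (a) lets us assume $|p|_\sigma>0$. Fix a small $\gamma<|p|_\sigma/10$, and $l>j$ with $V_l$ $\gamma$-round in $\sigma$. Fix a positive $\gamma'<\gamma$ smaller than $\operatorname{dist}(f_\sigma(V_{l+1}),f_\sigma(\partial V_l))$. For large $k$, the node $V_k$ is $\gamma'$-round in $\sigma$-most $A$. The witnessing hole $h$ has $|h|_A>\gamma$, so it is also the witness for $V_l$.

For $z\in f_A(V_k\setminus h)$, take the shortest segment from $z$ to $f_A(h)$, without its final point. It lies in $f_A(V_l)$. Together with the disks it meets, it forms a connected set of diameter at most $3\gamma$ whose closure meets $f_A(h)$. Lemma 3, applied to the preimage of this set, shows that $V_k$ is $C(\log(R/3\gamma))^{-1/4}$-round in $A'$. ∎

Fix a state $\sigma$ and an end $p$. Write $V_j=V_j(p)$ and $W_j=V_j\setminus\operatorname{int}V_{j+1}$. A cutset $A$ is *$\sigma$-like on $W_j$* if:

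- every hole meeting $\operatorname{int}W_j$ lies in $\operatorname{int}W_j$; and
- some homeomorphism of $\mathbb C$ equals $f_\sigma$ near $\partial W_j$, maps these holes onto round disks, and is a $2$-quasiconformal diffeomorphism on the rest of $W_j$.

This holds for $\sigma$-most $A$. To see it, take a smooth cutoff $\chi$ equal to $1$ near $f_\sigma(\partial W_j)$ and supported close to it. Then $\psi_A=\mathrm{id}+\chi\cdot(f_\sigma\circ f_A^{-1}-\mathrm{id})$ tends to the identity in $C^1$, and $\psi_A\circ f_A$ is the required map.

A state $\tau$ is *$\sigma$-like on $W_j$* if $\tau$-most cutsets are. This is a clopen condition. It depends only on the restriction of $\tau$ to the ends in $W_j$, so it holds when $\tau$ agrees with $\sigma$ there.

The next lemma is a uniform version of Rajala's argument for rounding one component [R, Section 2].

**Lemma 11.** *Fix $\sigma,p,k_0$ and $\gamma>0$. For all sufficiently large $k$ the following holds. If $m\ge k$ and $A$ is $\sigma$-like on $W_j$ for $k_0\le j<m$, then*
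$$f_A(V_k)\subset N_\gamma(\operatorname{conv}f_A(V_m)).$$

*Proof.* Put $Z_j=f_\sigma(V_j)$ and $Z=f_\sigma(p)$. Choose $\rho_1$ with $N_{2\rho_1}(Z)\subset Z_{k_0}$. Given $\rho_i$, choose $j$ such that every disk in $Z_j\setminus Z$ has diameter less than $\rho_i/2$. This is possible since the area of $Z_j\setminus Z$ tends to $0$. Then choose $\rho_{i+1}<\rho_i/4$ with $N_{2\rho_{i+1}}(Z)\subset\operatorname{int}Z_j$.

Take $n$ large in terms of $\gamma$, and any $k>k_0$ with $Z_k\subset N_{\rho_n}(Z)$. These choices do not depend on $A$ or $m$.

The maps in the definition of "$\sigma$-like" combine into a homeomorphism $\Phi:V_{k_0}\to Z_{k_0}$ with $\Phi(V_j)=Z_j$ for $k_0\le j\le m$. Take the pull-back metric of $g=f_A\circ\Phi^{-1}$ on $Z_{k_0}\setminus Z_m$, and zero elsewhere. It has mass at most $C$.

Let $\zeta\in Z_k$, and choose $z\in Z$ within distance $\rho_n$ of it. By construction, no disk of this metric meets two of the annuli about $z$ in Lemma 1. So some circle $S$ about $z$, surrounding $\zeta$, has length at most $C/\sqrt n\le\gamma$.

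If $S$ meets $Z_m$, then $g(S)\subset N_\gamma(f_A(V_m))$. Otherwise $g(S)$ has diameter at most $\gamma$ and surrounds $g(z)\in f_A(V_m)$. In both cases $g(S)$ lies in the convex set $N_\gamma(\operatorname{conv}f_A(V_m))$. Hence so does the point $g(\zeta)$ inside it. ∎

Let $\mathcal L_p(\sigma)$ be the set of states that are $\sigma$-like on every $W_j$ and in which $p$ is round. By Lemma 11, for each $\gamma$ there is one threshold beyond which $V_k$ is $2\gamma$-round in *all* these states. Hence $\mathcal L_p(\sigma)$ is closed. So is its subset
$$\mathcal R_p(\sigma)=\{\tau:\ \tau\text{ agrees with }\sigma\text{ off }\{p\},\text{ and }p\text{ is round in }\tau\}.$$

## 6. Rounding finitely many ends

Fix a state $\sigma$. Let $\lim_m$ denote the limit along a fixed free ultrafilter on $\mathbb N$. For finite $F\subset K$ and a cutset $A$ whose holes have level greater than $m$, obtain $A(F,m)$ by making each $V_m(p)$, $p\in F$, a hole. Define
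$$\sigma_F=\lim_m\lim_{A\to\sigma}A(F,m)\in\mathcal X,\qquad s_F(x)=\lim_m\lim_{A\to\sigma}|V_m(x)|_{A(F,m)}\quad(x\in K).$$
The first limit is taken in $\beta\mathcal C$.

The state $\sigma_F$ agrees with $\sigma$ off $F$. The states $\sigma_F$ and $\sigma_{F'}$ agree on a clopen set $U$ if $F\cap U=F'\cap U$. By (1),
$$\sum_{x\in F}s_F(x)^2\le16. \tag{4}$$

Let $p\in F$, and let $U$ be a node with $F\cap U=\{p\}$. By Lemma 11, for each $\gamma>0$ and all large $k$,
$$f_B(V_k(p))\subset N_\gamma(f_B(h_p))\quad\text{for }\sigma_F\text{-most }B, \tag{5}$$
where $h_p$ is the hole of $B$ containing $p$. The threshold for $k$ depends on $\sigma,p,U,\gamma$, but not otherwise on $F$. In particular $\sigma_{\{p\}}\in\mathcal R_p(\sigma)$.

**Lemma 12.** *For every $\delta>0$ there is $\delta'>0$ such that the following holds for every end $p$ and node $U\ni p$. Here $F$ ranges over finite subsets of $K$.*

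*(a) There is a node $V$ with $p\in V\subset U$ such that, if $F\cap U\subset\{p\}$ and $s_{F\cup\{p\}}(p)\le\delta'$, then $s_F(x)\le\delta$ for all $x\in V$.*

*(b) There are a node $V$ with $p\in V\subset U$ and a finite set of ends $S\subset U$ with $S\cap V=\{p\}$ such that, if $S\subset F$ and $F\cap(U\setminus V)\subset S$, then $s_F(x)\le\delta$ for all $x\in V\setminus\{p\}$.*

*Proof.* (a) By (5), we can choose $V$, independently of $F$, so that the hypotheses give $|V|_{A(F\cup\{p\},m)}\le3\delta'$ for most $m$ and $A$. The cutset $A(F,m)$ differs from this one only inside $V$. For suitable $\delta'$, Corollary 4 gives $|V|_{A(F,m)}\le\delta$. This proves (a). Taking $U$ small, we also get, for all $F$ and $x$,
$$s_{F\cup\{x\}}(x)\le\delta'\ \Longrightarrow\ s_F(x)\le\delta. \tag{6}$$

(b) Suppose no pair $(V,S)$ works. Start with $V^0=U$ and $S_0=\{p\}$. The failure of $(V^n,S_n)$ gives a finite set $F_n\supset S_n$ with $F_n\cap(U\setminus V^n)\subset S_n$, and an end $x_n\in V^n\setminus\{p\}$ with $s_{F_n}(x_n)>\delta$. Add $x_n$ to $F_n$. By (6), we then have $s_{F_n}(x_n)>\delta'$.

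Put $S_{n+1}=F_n\cap U$. By (5), choose a node $V^{n+1}\subsetneq V^n$ with $S_{n+1}\cap V^{n+1}=\{p\}$ and
$$f_B(V^{n+1})\subset N_{\delta'/3}(f_B(h_p))\quad\text{for }\sigma_{F_n}\text{-most }B.$$

Let $\tau$ be a cluster point of the states $\sigma_{F_n}$. The sets $F_l$ with $l\ge n$ coincide on $U\setminus V^{n+1}$, so $\tau$ agrees with $\sigma_{F_n}$ there. Apply Lemma 11 to $\tau$, with $V_{k_0}=U$ and $\gamma=\delta'/3$. It gives $k$, independent of $n$, such that for large $n$
$$f_B(V_k(p))\subset N_{2\delta'/3}(f_B(h_p))\quad\text{for }\sigma_{F_n}\text{-most }B.$$
For large $n$, the hole containing $x_n$ lies in $V_k(p)$ and differs from $h_p$. Hence $s_{F_n}(x_n)\le2\delta'/3$, a contradiction. ∎

**Proposition 13.** *For every state $\sigma$ and $\varepsilon>0$ there is a finite set $F\subset K$ with $s_F(x)\le\varepsilon$ for all $x\notin F$.*

*Proof.* We construct a random set to which Proposition 8 applies. The use of a fixed point was suggested by the stable lotteries of [CJMW].

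Take $\delta,\eta$ from Proposition 8. Use Lemma 12 with $\delta/2$ in place of $\delta$, and let $\delta'$ be the resulting constant. Put $\theta=\eta/3$ and $M=16/(\theta\delta'^2)$, and fix an integer $d>2M/\theta$.

*Step 1: partitions.* We build successively finer cutsets $\mathcal P_0,\dots,\mathcal P_{d+1}$ and finite sets of ends $X_0\subset\dots\subset X_{d+1}$. Let $\mathcal P_0$ consist of the nodes of level one, and let $X_0=\emptyset$.

At stage $l\ge1$, choose for each end $p$ a node $U\ni p$ that is properly contained in a member of $\mathcal P_{l-1}$ and satisfies $U\cap X_{l-1}\subset\{p\}$. If $l\le d$, apply Lemma 12(b). If $l=d+1$, apply Lemma 12(a) and put $S=\{p\}$.

Finitely many of the resulting nodes $V$ cover $K$. Let $\mathcal P_l$ consist of the maximal ones among them. For $v\in\mathcal P_l$, write $p_v,U_v,S_v$ for the associated data. Put $X_l=X_{l-1}\cup\bigcup_{v\in\mathcal P_l}S_v$. Call the members of $\mathcal P_{d+1}$ *leaves*.

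*Step 2: a fixed point.* Let $y\in[0,1]^{\mathcal P_{d+1}}$. For $v\in\mathcal P_l$, let $y(v)$ be the sum of $y$ over the leaves in $v$. Fix a continuous $\varphi:[0,\infty)\to[0,1]$ that vanishes on $[0,\theta/2]$ and equals $1$ on $[\theta,\infty)$. For an end $x$, let $t_x$ be the maximum of $0$ and the following numbers:

- $\varphi(y(v))$, for each $v\in\mathcal P_1\cup\dots\cup\mathcal P_d$ with $x\in S_v$;
- $y_v$, if $x=p_v$ for a leaf $v$.

Let $F\subset X_{d+1}$ contain each $x$ independently with probability $t_x$. For a leaf $v$ put
$$u_v(y)=\mathbb P\big(s_{F\cup\{p_v\}}(p_v)>\delta'\big).$$
This is continuous in $y$. By Brouwer's theorem, the map that sends each $y_v$ to $y_v+u_v(y)-\theta$, truncated to $[0,1]$, has a fixed point. Use this $y$ from now on. Then
$$y_v>0\ \Rightarrow\ u_v\ge\theta,\qquad y_v<1\ \Rightarrow\ u_v\le\theta .$$
The event defining $u_v$ is independent of whether $p_v\in F$. So (4) gives $\theta\sum y_v\le\sum t_{p_v}u_v\le16/\delta'^2$. Thus $\sum y_v\le M$.

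*Step 3: every end is usually small.* We claim that
$$\mathbb P(s_F(x)>\delta/2)\le2\theta<\eta\quad\text{for every }x\in K\text{ with }t_x<1. \tag{7}$$
Let $v_l$ be the member of $\mathcal P_l$ containing $x$.

Suppose first that $y(v_d)<\theta$, and put $v=v_{d+1}$. We have $U_v\subset v_d$ and $U_v\cap X_d\subset\{p_v\}$. So $F\cap U_v\subset\{p_v\}$ with probability at least $1-\theta$. Also $y_v<1$, so $u_v\le\theta$. Lemma 12(a) gives (7).

Suppose now that $y(v_d)\ge\theta$. Since $d>2M/\theta$, some $l\in\{1,\dots,d\}$ has $y(v_{l-1})-y(v_l)<\theta/2$. Put $v=v_l$. Then $y(v)\ge\theta$, so $S_v\subset F$ almost surely. In particular $x\ne p_v$.

Consider an end $q\in U_v\setminus(v\cup S_v)$. It does not belong to $X_{l-1}$. Suppose $q\in S_w$ with $w\in\mathcal P_j$ and $l\le j\le d$. Then $q$ and $w$ lie in the same member of $\mathcal P_{j-1}$, and $w\neq v$. Hence $w\subset v_{l-1}\setminus v$, and so $\varphi(y(w))=0$.

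Thus $t_q$ can only come from a leaf in $v_{l-1}\setminus v$, and these probabilities sum to less than $\theta/2$. So $F\cap(U_v\setminus v)\subset S_v$ with probability at least $1-\theta/2$. Lemma 12(b) gives (7).

*Step 4.* Suppose that each $F\subset X_{d+1}$ has an end $x_F\notin F$ with $s_F(x_F)>\varepsilon$. Let $I$ be the finite set consisting of $X_{d+1}$ and all the $x_F$. By the definition of $s_F$, we can choose $m$ and $A$ such that the nodes $V_m(x)$, $x\in I$, are disjoint and the sizes $d_F(x)=|V_m(x)|_{A(F,m)}$ satisfy
$$d_F(x_F)>\varepsilon,\qquad d_F(x)\le s_F(x)+\delta/2$$
for all $F\subset X_{d+1}$ and $x\in I$. By (7), this contradicts Proposition 8. ∎

## 7. Proof of the Main Theorem

A state $\sigma$ is *$\varepsilon$-good* if every end $x$ is round in $\sigma$ or has $|x|_\sigma<\varepsilon$. A nonempty closed set $\mathcal F\subset\mathcal X$ is *admissible* if it has the following two properties.

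**(G)** For $\sigma,\sigma'\in\mathcal F$ and clopen $U$, some $\tau\in\mathcal F$ agrees with $\sigma$ on $U$ and with $\sigma'$ on $K\setminus U$.

**(R)** For $\sigma\in\mathcal F$ and $p\in K$, the set $\mathcal F\cap\mathcal R_p(\sigma)$ is nonempty.

The set $\mathcal X$ is admissible. For (G), take $\lim_{A\to\sigma}\lim_{A'\to\sigma'}\big(A|U\cup A'|(K\setminus U)\big)$. For (R), take $\sigma_{\{p\}}$.

Both properties ask $\mathcal F$ to meet certain closed sets. By compactness, the intersection of a chain of admissible sets is therefore admissible. By Zorn's lemma there is a minimal admissible set.

**Lemma 14.** *Every admissible set $\mathcal F$ contains an $\varepsilon$-good state, for every $\varepsilon>0$.*

*Proof.* Take $\sigma\in\mathcal F$, and let $F$ be given by Proposition 13 for a small number $\varepsilon_1$. Apply (R) successively at the points of $F$. We get $\tau\in\mathcal F$ that agrees with $\sigma$ off $F$. By Lemma 10(b), every $p\in F$ is round in $\tau$. By Lemma 9, each $f_\tau(p)$, $p\in F$, is a disk or a point.

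Fix $x\notin F$, and $0<\gamma\le\varepsilon_1$ with $\gamma^2|F|\le1$. For large $m$ and $\tau$-most $B$, each $V_m(p)$ with $p\in F$ is $\gamma$-round in $B$, and $\operatorname{conv}f_B(V_m(p))$ misses $f_B(V_m(x))$.

The cutset $B(F,m)$ depends only on the holes of $B$ outside these nodes, where $\tau$ and $\sigma$ agree. So we can choose $m$ such that, in addition, $|V_m(x)|_{B(F,m)}<2\varepsilon_1$ for $\tau$-most $B$.

The pull-back metric of $f_B\circ f_{B(F,m)}^{-1}$ has mass at most $C$ on $\mathbb D(0,4)$, by (1) and the choice of $\gamma$. Apply Lemma 1 about a point of $f_{B(F,m)}(V_m(x))$, with radii between $2\varepsilon_1$ and $1$. Then apply Lemma 2, taking for $C_1,C_2$ the convex hulls of the $f_B$-images of the huge holes. These sets miss $f_B(V_m(x))$ and lie in the $\gamma$-neighborhoods of disjoint disks.

We obtain $|x|_\tau\le C(\log(1/\varepsilon_1))^{-1/4}$, which is less than $\varepsilon$ when $\varepsilon_1$ is small. ∎

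**Lemma 15.** *If $\mathcal F$ is admissible, then so is*
$$\mathcal G=\bigcap_{\varepsilon>0}\overline{\{\sigma\in\mathcal F:\ \sigma\text{ is }\varepsilon\text{-good}\}}.$$

*Proof.* The set $\mathcal G$ is closed. It is nonempty by Lemma 14 and compactness.

For (G), let $\sigma,\sigma'\in\mathcal G$ and let $U$ be clopen. Given $\varepsilon$ and neighborhoods of $\sigma$ and $\sigma'$, choose $\varepsilon'$-good states of $\mathcal F$ in these neighborhoods and apply (G) to them. For small $\varepsilon'$ the result is $\varepsilon$-good, by Lemma 10. Take a cluster point as $\varepsilon\to0$ and the neighborhoods shrink. It lies in $\mathcal G$. It has the required agreements because agreement is a closed relation.

For (R), fix $\sigma\in\mathcal G$ and $p\in K$, and use the notation $V_j,W_j$ of Section 5. Let $\varepsilon>0$, $k\in\mathbb N$ and a neighborhood $O$ of $\sigma$ be given. Being $\sigma$-like on $W_j$ is an open condition satisfied by $\sigma$. So we can choose

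- $\sigma'\in\mathcal F\cap O$ that is $\sigma$-like on $W_j$ for all $j<k$, and
- for each $j\ge k$, a state $\sigma_j\in\mathcal F$ that is $\sigma$-like on $W_j$.

We can take each of these states $\varepsilon'$-good with its own $\varepsilon'$. Use the value that Lemma 10 gives for $\varepsilon$ and the set of ends outside $V_k$, respectively in $W_j$.

By repeated use of (G) and compactness, some state of $\mathcal F$ agrees with $\sigma'$ outside $V_k$ and with $\sigma_j$ on the ends in $W_j$ for every $j\ge k$. Apply (R) to this state at $p$. The resulting $\tau\in\mathcal F$ is $\varepsilon$-good by Lemma 10. It lies in $\mathcal L_p(\sigma)$ and agrees with $\sigma'$ outside $V_k$.

Take a cluster point of these states as $\varepsilon\to0$, $k\to\infty$ and $O$ shrinks. It lies in $\mathcal G$ and in the closed set $\mathcal L_p(\sigma)$. It agrees with $\sigma$ outside every $V_k$. So it belongs to $\mathcal G\cap\mathcal R_p(\sigma)$. ∎

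*Proof of the Main Theorem.* The case $\Omega=\hat{\mathbb C}$ is trivial. Otherwise let $\mathcal F$ be a minimal admissible set. By Lemma 15, $\mathcal G=\mathcal F$. So for each $\varepsilon$ the $\varepsilon$-good states are dense in $\mathcal F$.

Let $O_\varepsilon$ be the set of $\sigma\in\mathcal F$ such that every end lies in a node that is $\varepsilon$-round in $\sigma$. Finitely many such nodes cover $K$, so $O_\varepsilon$ is open in $\mathcal F$. It contains the $\varepsilon$-good states of $\mathcal F$, so it is dense.

By Baire's theorem for compact Hausdorff spaces, there is $\sigma\in\bigcap_nO_{1/n}$. By Lemma 9, $f_\sigma(\Omega)$ is a circle domain.

Since $f_\sigma=\lim_{A\to\sigma}f_A$, we can choose cutsets $A_j$ inductively so that:

- the level of every hole of $A_j$ exceeds $j$ and exceeds all levels occurring in $A_{j-1}$;
- $f_{A_j}$ is within spherical distance $1/j$ of $f_\sigma$ on $\overline{\Omega_j}$.

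The domains $D_j=D_{A_j}$ increase and satisfy $\Omega_j\subset D_j\subset\Omega$. They form a refinement of $(\Omega_j)$, and $f_{A_j}\to f_\sigma$ locally uniformly. Passing to the three-point normalization composes these maps with a convergent sequence of Möbius transformations, so the limit still maps onto a circle domain. ∎
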